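# Inverting the determinant in four variables

Claude

*Autonomous unpublished manuscript*

**Abstract.** In 2012, Kayal showed that a matrix of linearly independent linear forms can be recovered from its determinant in polynomial time. We do the same for a random integer matrix in only four variables, by proving a separation bound for the periods of random smooth surfaces that carry prescribed curves.

**Contents.** 1. Introduction. 2. Background. 3. The main theorem. 4. Examples. 5. Estimates for the Hodge norm. 6. Separation of periods. 7. Equations for the adjugate matrix. A. Computing periods.

## 1. Introduction

A *determinantal representation* of a form $f$ of degree $d$ is a $d\times d$ matrix of linear forms with determinant $f$. In 1902, Dixon [Dix] constructed such matrices for plane curves. In four variables and degree $d\ge4$, a general form has no representation, and a representation of a smooth surface amounts to a special line bundle on it [Bea]. In more variables, determinants are always singular.

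Kayal [Kay] studied the problem of recovering the linear forms from their determinant. He solved it in polynomial time when the entries are linearly independent, which requires $d^2$ variables; see also [GGKS]. Later work covers random products of linear matrices in many variables [KNS] and read-once determinants [ACG]. None of this applies in four variables. There, elimination in the $4d^2$ unknown coefficients takes exponential time, and the surface has no singular points from which to start.

Geometrically, the task is to find a divisor class. Lairez and Sertöz [LS1] search for divisor classes by applying lattice reduction to numerical periods. Their method is heuristic, because a period might be extremely small without vanishing. For quartics they proved a separation bound [LS2], which calls for exponentially many digits in the size of the class. For an explicitly given family of elliptic surfaces, the generic Picard lattice can be certified [DJPT].

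Here we show that polynomially many digits suffice for most members of a family, in every degree, provided that the family satisfies an infinitesimal Noether–Lefschetz condition. The algorithm sees a single equation and is not told the family. We deduce that a random quaternary determinant can be inverted in polynomial time. Theorem 3.1 gives the precise statement.

The proof has two parts. First, a short integral class that is almost of type $(1,1)$, but does not belong to the family, has a period with a derivative that is not too small. That period is therefore small on very few members. A derivative bound of this kind appears for quartics in [LS2], and the union bound over short vectors follows the analysis of subset sums in [LO].

Second, we pass from the class to the matrix. The periods of the class give linear equations for the entries of the adjugate matrix. Solving for the adjugate first is Dixon's method, and it was carried out for Kasteleyn matrices in [GGK]. Recovering an ideal from the annihilator of a Hodge class is the method of [MS, CPS]. In our situation these equations give only the span of the entries. We show that two further systems of linear equations give the Jordan product of matrices on this span, and the representation follows.

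Section 2 collects the background. Section 3 states the results and describes the reconstruction, and Section 4 gives examples. The proofs occupy Sections 5, 6 and 7. Appendix A bounds the cost of computing periods.

## 2. Background

### 2.1 Some notation

Throughout, $d\ge4$ and $S=\mathbb C[x_0,\dots,x_3]$. We write $|g|$ for the sum of the absolute values of the coefficients of $g$. A form $f\in S_d$ is *smooth* if the surface $X_f=\{f=0\}$ is smooth. Its partial derivatives generate the ideal $J$. Put $\Phi=x_0^d+x_1^d+x_2^d-x_3^d$.

Let $\operatorname{Disc}f$ be the resultant of the partial derivatives, an integer polynomial of degree $\nu=4(d-1)^3$ in $f$. Macaulay's formula [CLO, Chapter 3] expresses it as a quotient of two determinants of size $O(d^3)$, and the denominator is nonzero at $\Phi$. Gelfond's inequality for factors of polynomials [BG, §1.6] bounds its coefficients by $2^{d^{O(1)}}$.

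For $s\ge d$, we call $f$ *$s$-bounded* if $|f|\le2^s$ and $|\operatorname{Disc}f|\ge2^{-s}$.

**Convention.** Given $s$, the letter $E$ denotes a positive quantity at most $2^{s^{O(1)}}$, which may change from line to line. All implied constants are absolute.

The *size* of a rational object is its number of bits, with forms written densely. We use the standard polynomial-time algorithms for linear algebra, Hermite normal form, approximation of roots, and factorization over number fields [LLL, Len].

### 2.2 The Hodge norm

Let $f$ be smooth, with hyperplane class $h$. Let $\Lambda\subset H^2(X_f,\mathbb Z)$ be the orthogonal complement of $h$, a nondegenerate lattice of rank $r\le d^3$. The space $H=\Lambda\otimes\mathbb C$ has a Hodge decomposition and a Hodge filtration $F^\bullet$. The *Hodge norm* is given by
$$\|\xi\|^2=\xi^{2,0}\cdot\overline{\xi^{2,0}}-\xi^{1,1}\cdot\overline{\xi^{1,1}}+\xi^{0,2}\cdot\overline{\xi^{0,2}} .$$
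It is self-dual: $\|\xi\|=\max_{\|\xi'\|=1}|\xi\cdot\xi'|$. For real $\gamma$,
$$\|\gamma\|^2=4\|\gamma^{0,2}\|^2-\gamma^2. \tag{1}$$
By the Lefschetz $(1,1)$ theorem, $\gamma\in\Lambda$ is a divisor class if and only if $\gamma^{0,2}=0$.

### 2.3 Residues and periods

For $g\in S_{kd-4}$, let $\omega(g)=\omega_f(g)\in H$ be the residue of $g\Omega/f^k$, where $\Omega=\sum(-1)^ix_i\,dx_0\cdots\widehat{dx_i}\cdots dx_3$. The numbers $\gamma\cdot\omega(g)$ are the *periods* of $\gamma$. We need four known facts.

**(R1)** [Gri]. For $k=1,2,3$, the map $\omega$ sends $S_{kd-4}$ onto $F^{3-k}$ and induces an isomorphism $(S/J)_{kd-4}\cong F^{3-k}/F^{4-k}$. For $k\ge4$ we have $S_{kd-4}\subset J$. For $k\ge2$ the pole order is reduced by
$$\omega\Big(\sum a_i\partial_if\Big)=\frac1{k-1}\,\omega\Big(\sum\partial_ia_i\Big).$$

**(R2)** [Gri]. Identify the cohomology of nearby surfaces by parallel transport. For small $p\in S_d$,
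$$\omega_{f+p}(g)=\sum_{j\ge0}\binom{-k}{j}\,\omega_f(gp^j).$$

**(R3)** [CG, SS]. Let $\operatorname{res}$ be the Grothendieck residue for the partials of $f$, a functional on $S$ supported in degree $4d-8$. For $k\le3$, $g\in S_{kd-4}$ and $g'\in S_{(4-k)d-4}$,
$$\omega(g)\cdot\omega(g')=c_k\operatorname{res}(gg'),\qquad |c_k|=\frac{4\pi^2d}{(k-1)!\,(3-k)!}\ge1 .$$
Let $\operatorname{Bez}(x,y)$ be the determinant of the matrix of divided differences of the partials. Then $g(x)\equiv\operatorname{res}_y\big(\operatorname{Bez}(x,y)g(y)\big)$ modulo $J$.

**(R4)** [Pha, Ser]. For $f=\Phi$, the lattice $\Lambda$ is generated by the Pham classes $\sigma_\beta$, $\beta\in(\mathbb Z/d)^4$. Their intersection numbers are bounded integers given by a closed formula. For $\zeta=e^{2\pi i/d}$ and positive integers $a_i$ with sum $kd$,
$$\sigma_\beta\cdot\omega\Big(\prod x_i^{a_i-1}\Big)=-\zeta^{a\cdot\beta}\prod_{j=1}^{k-1}\Big(1-\frac{a_3}{jd}\Big)\prod_{i=0}^2\frac{(1-\zeta^{-a_i})\Gamma(a_i/d)}{d}\Big/\,\Gamma\Big(\frac{a_0+a_1+a_2}d\Big).$$

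### 2.4 Determinantal surfaces

Let $A(x)=\sum_{i=0}^3x_iA_i$ be a $d\times d$ matrix with $f=\det A(x)$ smooth. Two matrices are *equivalent* if they differ by constant invertible factors on the left and right. For a constant matrix $B$, define $q_j(B)\in S_{d-j}$ by
$$\det(A(x)+tB)=f+tq_1(B)+t^2q_2(B)+t^3q_3(B)+\cdots.$$
Thus $q_1(B)=\operatorname{tr}(B\operatorname{adj}A(x))$ and $q_1(A_i)=\partial_if$.

Let $I$ be the ideal generated by the entries of $\operatorname{adj}A(x)$. It contains $J$, so it has codimension $4$. By Gulliksen and Negård [GN], it then has the minimal resolution
$$0\to S(-2d)\to S(-d-1)^{d^2}\to S(-d)^{2d^2-2}\to S(-d+1)^{d^2}\to I\to0 .$$
Hence *$S/I$ is Gorenstein with socle degree $2d-4$, and $q_1$ is an isomorphism from the space of matrices onto $I_{d-1}$.*

Since $I$ has no zeros in $\mathbb P^3$, the surface $X_f$ is isomorphic to the complete intersection $\{A(x)y=0\}\subset\mathbb P^3\times\mathbb P^{d-1}$. Let $c$ be the hyperplane class of the second factor. Expanding $(h+c)^d$ gives $c\cdot h=\binom d2$ and $c^2=\binom d3$. Therefore
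$$\lambda=2c-(d-1)h\in\Lambda,\qquad\lambda^2=-\frac{d^3-d}3. \tag{2}$$

## 3. The main theorem

**Theorem 3.1.** *There are an absolute constant $C$ and a deterministic algorithm with the following property. Let $d\ge4$ and $b\ge d^C$. Let $A_0,\dots,A_3$ be $d\times d$ matrices whose entries are independent uniform integers in $[-2^b,2^b]$. Given $b$ and $f=\det A(x)$, the algorithm runs in time polynomial in $d$ and $b$. With probability at least $1-2^{-d}$, it returns a number field $K$ of degree at most $d$ and a matrix of linear forms over $K$ that has determinant $f$ and is equivalent to $A(x)$ or to its transpose.*

The determinant cannot distinguish a matrix from its transpose, so this ambiguity is unavoidable. The theorem is deduced in Section 3.2 from the next results, which are proved in Sections 6 and 7.

### 3.1 Planted classes

A *family of size $\ell$* is a polynomial $f_u\in\mathbb Z[u_1,\dots,u_m][x]$, homogeneous of degree $d$ in $x$, such that $m$, $d$ and the degree in $u$ are at most $\ell$, and the coefficients have absolute value at most $2^\ell$. Let $U\subset\mathbb C^m$ be the set where $f_u$ is smooth. Let $I_u\subset S$ be the ideal generated by all $\partial f_u/\partial x_i$ and $\partial f_u/\partial u_j$.

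**Definition 3.2.** The family has *$\rho$ planted classes* if the following hold.

1. Over $U$ there is a local system $W\subset\Lambda\otimes\mathbb Q$ of rank $\rho$, each fibre of which is spanned by divisor classes $\lambda\in\Lambda$ with $-\lambda^2\le2^\ell$.
2. For some $u\in U$, we have $\dim(S/I_u)_{2d-4}=\rho$.

The second condition says that no class outside $W\otimes\mathbb C$ stays of type $(1,1)$ to first order. This is the infinitesimal Noether–Lefschetz criterion of [CGGH]. Put $\mathbb G_b=2^{-b}\mathbb Z\cap[-1,1]$.

**Theorem 3.3.** *There is an absolute constant $C_0$ with the following property. Consider a family of size $\ell$ with $\rho$ planted classes. Let $n\ge\ell$ and $b\ge n^{C_0}$, and choose $u$ uniformly in $\mathbb G_b^m$. With probability at least $1-2^{-n}$, the form $f_u$ is smooth and*
$$\|\gamma^{0,2}\|>2^{-n^{C_0}}\quad\text{for all }\gamma\in\Lambda\setminus W\text{ with }\gamma^2\ge-2^n. \tag{3}$$

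For a smooth rational $f$, Proposition A.1 provides a basis of $\Lambda$ whose intersection matrix and periods can be computed in polynomial time. Algorithms represent classes by their coordinates in this basis.

**Theorem 3.4.** *There is a deterministic algorithm which takes a smooth rational form $f$ and an integer $n$, and runs in time polynomial in $n$ and the size of $f$, with the following property. Suppose that $f$ is a multiple of a member $f_u$ of a family as above, that $n\ge2\ell^3$, and that (3) holds. Then the algorithm returns a basis of $W\cap\Lambda$.*

By (3), this lattice contains every divisor class $\gamma\in\Lambda$ with $\gamma^2\ge-2^n$.

### 3.2 Reconstructing the matrices

In the setting of Section 2.4, let $\gamma$ be a nonzero multiple of $\lambda$, and put $P(g)=\gamma\cdot\omega(g)$.

**Proposition 3.5.** *For every constant matrix $B$, the forms $q_j=q_j(B)$ satisfy*
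$$P(Gq_1)=0\qquad(G\in S_{d-3}), \tag{4}$$
$$P(Gq_2)=P(Gq_1^2)\qquad(G\in S_{d-2}), \tag{5}$$
$$P(Gq_3)=2P(Gq_1q_2)-P(Gq_1^3)\qquad(G\in S_{d-1}). \tag{6}$$
*The solutions $q_1\in S_{d-1}$ of (4) are exactly the elements of $I_{d-1}$. Given $q_1$, equations (5) and (6) determine $q_2$ and $q_3$.*

So we can solve for $q_2(B)$ and $q_3(B)$ without knowing $B$. These give the traces of the square and the cube of $A_0^{-1}B$, which is enough to recover the matrices.

**Theorem 3.6.** *Let the $A_i$ be integer matrices with entries in $[-2^b,2^b]$. Suppose that $f$ is smooth, that $A_0$ is invertible, and that $A_0^{-1}A_1$ has distinct eigenvalues. Given $f$, $b$ and a nonzero $\gamma\in\Lambda\cap\mathbb Q\lambda$, an output as in Theorem 3.1 can be computed in time polynomial in $d$, $b$ and the size of $\gamma$.*

*Proof of Theorem 3.1.* By Section 4.1, determinants form a family of size $\ell=4d^2$ with one planted class $\lambda$. Dividing the entries by $2^b$ gives a uniform point of $\mathbb G_b^m$. Take $n=2\ell^3$, and take $C$ so large that $d^C\ge n^{C_0}$. By Theorems 3.3 and 3.4, outside probability $2^{-n}$ the form $f$ is smooth and we obtain a generator of $\Lambda\cap\mathbb Q\lambda$.

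The other hypotheses of Theorem 3.6 fail only on the zero set of a nonzero polynomial of degree $O(d^2)$. This has probability $O(d^22^{-b})$. The total probability of failure is less than $2^{-d}$. On the exceptional inputs we stop the algorithm at its time bound. ∎

**Remark 3.7.** These are average-case results, and the coefficients must have polynomially many bits. We have not optimized the exponents. We prove nothing about entries of bounded size or about finite fields. Nor do we exclude divisor classes outside $W$ with $\gamma^2<-2^n$.

## 4. Examples

### 4.1 Determinants

Let $u$ consist of the $4d^2$ entries of the $A_i$. The set $U$ is nonempty: place the linear factors of $x_0^d+x_1^d$ on the diagonal and those of $\pm(x_2^d-x_3^d)$ on the cyclic superdiagonal to obtain $\Phi$. The class $\lambda$ is locally constant on $U$, and (2) bounds its square.

The derivatives with respect to $u$ are the products of a variable with a cofactor, so they span $I_d$. Since $2d-4\ge d$, we get $(I_u)_{2d-4}=I_{2d-4}$, which has codimension one. So the family has size $4d^2$ and one planted class.

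### 4.2 Complete intersection curves

Let $f=g_1g_1'+g_2g_2'$, with $\deg g_i=e_i<d/2$, and let $u$ consist of the coefficients of the four factors. If $f$ is smooth, the factors have no common zero. They then generate a complete intersection ideal with socle degree $2d-4$, which agrees with $I_u$ in that degree.

The curve $Z=\{g_1=g_2=0\}$ gives the class $\lambda=dZ-e_1e_2h$. By adjunction,
$$\lambda^2=-d\,e_1e_2(d-e_1)(d-e_2).$$
So this is a family of size $O(d^3)$ with one planted class. Theorem 3.4 finds the class of the hidden curve, up to scale, from the equation of the surface alone.

### 4.3 All surfaces

The family of all forms of degree $d$ has $S_d\subset I_u$, so it satisfies Definition 3.2 with $\rho=0$. Theorem 3.3 then separates the holomorphic periods of a random surface of any degree, using polynomially many digits.

## 5. Estimates for the Hodge norm

We first control the Hodge norm of a flat class. This is the Schwarz lemma of Griffiths and Schmid [GS], with the dependence on the rank made explicit.

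**Lemma 5.1.** *Let $f_t$ be a holomorphic family of smooth forms over a disc, and let $\gamma$ be a flat section of $H$. On the concentric disc of half the radius, $\|\gamma\|_t$ varies by a factor of at most $e^{O(\sqrt r)}$.*

*Proof.* Rescale to the unit disc. Let $\theta$ be the Higgs field evaluated on $\partial_t$, with its Hilbert–Schmidt norm. The curvature formula for the Hodge metric [GS, Sim] gives, where $\theta\ne0$,
$$\partial_t\partial_{\bar t}\log|\theta|^2\ge c\,|[\theta,\theta^*]|^2/|\theta|^2$$
with $c>0$ absolute.

Let $Y$ act on $H^{p,2-p}$ by $p-1$. Then $[Y,\theta]=-\theta$, so
$$|\theta|^2=|\operatorname{tr}(Y[\theta,\theta^*])|\le\sqrt r\,|[\theta,\theta^*]|.$$
Hence $\partial_t\partial_{\bar t}\log|\theta|^2\ge c|\theta|^2/r$. Ahlfors' lemma gives $|\theta|=O(\sqrt r)$ for $|t|\le1/2$.

The flat connection differs from a unitary connection by $\theta\,dt+\theta^*d\bar t$. So $|d\log\|\gamma\||\le2|\theta||dt|$, and we integrate. ∎

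**Lemma 5.2.** *Let $f$ be $s$-bounded and $k\in\{1,2,3\}$.*

1. *For $g\in S_{kd-4}$, we have $\|\omega(g)\|\le E|g|$.*
2. *Every $\xi\in F^{3-k}$ equals $\omega(g_1)+\dots+\omega(g_k)$ with $g_i\in S_{id-4}$ and $|g_i|\le E\|\xi\|$.*

*Proof.* (1) Let $x$ be a unit vector, say with $|x_0|\ge1/2$. There is a linear form $l$ with $|l|\le E\|\nabla f(x)\|$ such that $f-lx_0^{d-1}$ is singular at $x$. The discriminant of this form vanishes, so $|\operatorname{Disc}f|\le E\|\nabla f(x)\|$. Thus $\|\nabla f\|\ge1/E$ on the unit sphere.

For $k=1$, the holomorphic form $\omega(g)$ has pointwise Fubini–Study norm $O(|g(x)|/\|\nabla f(x)\|)$, and $X_f$ has volume $O(d)$. This proves the case $k=1$.

For $k>1$, it suffices to treat a monomial $g=g'p$ with $\deg p=d$. The forms $f+tp$ are $(s+1)$-bounded on a disc of radius $1/E$. Let $\gamma\in H$. By induction and Lemma 5.1, $|\gamma\cdot\omega_{f+tp}(g')|\le E\|\gamma\|$ on the disc of half that radius. Cauchy's inequality and (R2) give $|\gamma\cdot\omega_f(g)|\le E\|\gamma\|$. Now use self-duality.

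(2) Write $\xi=\omega(g)$ with $g\in S_{kd-4}$. By (R3) and part 1, $|\operatorname{res}(gg')|\le E\|\xi\|$ for every monomial $g'$. Since $|\operatorname{Bez}|\le E$, the form $g_k=\operatorname{res}_y(\operatorname{Bez}(x,y)g(y))$ satisfies $|g_k|\le E\|\xi\|$. It is congruent to $g$ modulo $J$. So $\xi-\omega(g_k)$ lies in $F^{4-k}$ and has norm at most $E\|\xi\|$. We conclude by induction on $k$. ∎

**Corollary 5.3.** *Let $f$ be $s$-bounded and $\xi\in H$. Then $\|\xi\|\le E\max|\xi\cdot\omega(g)|$, where $g$ runs over the monomials of degrees $d-4$, $2d-4$ and $3d-4$. If $\xi\in H^{1,1}$, the monomials of degree $2d-4$ suffice.*

*Proof.* The first statement follows from self-duality and Lemma 5.2(2). For the second, apply that lemma to $\bar\xi\in F^1$, and use $\|\xi\|^2=-\xi\cdot\bar\xi$ and $\xi\cdot F^2=0$. ∎

Next we join $f$ to the Fermat form by a short chain of discs. Put $f_t=(1-t)\Phi+tf$.

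**Lemma 5.4.** *Let $f$ be $s$-bounded. There are points $0=t_0,t_1,\dots,t_T=1$ in $\mathbb Q(i)$, whose number and sizes are $s^{O(1)}$, such that $f_t$ is $s^{O(1)}$-bounded on each disc $|t-t_j|\le4|t_{j+1}-t_j|$. If $f$ is rational, the points can be found in time polynomial in $s$ and the size of $f$.*

*Proof.* The polynomial $D(t)=\operatorname{Disc}f_t$ has degree at most $\nu$ and coefficients at most $E$. Also $|D(0)|,|D(1)|\ge1/E$. So its roots are at distance at least $\delta$ from $0$ and $1$, for some power of two $\delta=1/E\le1$.

Consider the points $w=\frac12+\frac{ij}{8\nu}$ with $0\le j\le4\nu$. Seen from $0$, or from $1$, their directions differ by at least $1/(8\nu)$. So each root makes an angle less than $1/(16\nu)$ with at most one of the rays from $0$, and with at most one of the rays from $1$. Choose $w$ such that all roots make an angle at least $1/(20\nu)$ with both of its rays. For rational $f$, Macaulay's formula computes $D$, and approximate roots suffice for this choice.

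For $0\le\tau\le1$, the point $\tau w$ is at distance at least $c(\delta+\tau)/\nu$ from every root, where $c>0$ is a small rational constant. Subdivide $[0,w]$ at the parameters
$$\tau_j=\delta\big((1+c/16\nu)^j-1\big).$$
There are $O(\nu\log(2/\delta))$ of these below $1$. Subdivide $[w,1]$ symmetrically.

On the resulting discs $|t|\le2$, and the distance to the roots $z$ is at least $1/E$. Hence $|D(t)|=|D(0)|\prod_z|1-t/z|\ge1/E$. ∎

From the Gram matrix of the Pham classes we compute a basis of $\Lambda$ at $\Phi$, by Hermite normal form. Its coefficients are at most $2^{d^{O(1)}}$. Let $\gamma_1,\dots,\gamma_r$ be its transport to $f$ along the chain.

**Proposition 5.5.** *Let $f$ be $s$-bounded. Then $\|\gamma_i\|\le E$, and the coordinates of any $\xi\in H$ in this basis are at most $E\|\xi\|$. In particular, nonzero elements of $\Lambda$ have norm at least $1/E$, and for $R\ge1$ at most $(ER)^r$ elements have norm at most $R$.*

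*Proof.* At $\Phi$, the bound on the basis follows from (R4) and Corollary 5.3. Apply Lemma 5.1 to each of the $T$ discs to obtain it at $f$. It follows that $|\xi\cdot\gamma_i|\le E\|\xi\|$. The intersection matrix is a nonsingular integer matrix with entries at most $E$, so its inverse also has entries at most $E$. ∎

## 6. Separation of periods

Fix a family of size $\ell$ with $\rho$ planted classes. For $\xi\in H^{1,1}$, let $\phi_\xi$ be the functional $g\mapsto\xi\cdot\omega(g)$ on $S_{2d-4}$. By (R1), the map $\xi\mapsto\phi_\xi$ is an isomorphism onto the annihilator of $J_{2d-4}$.

**Lemma 6.1.** *For $u\in U$ and $w\in W\otimes\mathbb C$, the functional $\phi_w$ vanishes on $(I_u)_{2d-4}$. Hence this space has codimension at least $\rho$. If the codimension is $\rho$, every functional vanishing on it has the form $\phi_w$.*

*Proof.* For $g\in S_{d-4}$, the period $w\cdot\omega_{f_u}(g)$ vanishes identically in $u$. By (R2), its derivative in $u_j$ is $-\phi_w(g\,\partial f_u/\partial u_j)$. The other statements follow by counting dimensions. ∎

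### 6.1 Proof of Theorem 3.3

In this proof $s=n$. In particular, *$E$ does not depend on $b$.*

**Regular points.** Form the matrix whose columns are the coefficient vectors of the monomial multiples, in degree $2d-4$, of the generators of $I_u$. By Definition 3.2(2), it has a minor $\Delta_1(u)$ of order $\dim S_{2d-4}-\rho$ that is not identically zero. The product $\Delta=\Delta_1\operatorname{Disc}f_u$ is a nonzero integer polynomial of degree $D\le n^{O(1)}$.

For $2^{-b}\le\delta\le1$ we have
$$\Pr\big(|\Delta(u)|<\delta^{mD}\big)\le2mD\delta .$$
Indeed, view $\Delta$ as a polynomial in $u_m$. Its absolute value is at least $\delta^D$ times that of its leading coefficient, unless $u_m$ lies within $\delta$ of a root. That event has probability at most $2D\delta$. Now induct on $m$.

Take $\delta=2^{-n}/(4mD)$, and call $u\in[-1,1]^m$ *regular* if $|\Delta(u)|\ge\delta^{mD}$. For $C_0$ large, our random point is regular outside probability $2^{-n-1}$.

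On the complex polydisc of radius $2$, both factors of $\Delta$ and all coefficients of $f_u$ are at most $E$. So both factors are at least $1/E$ at a regular point. Moreover, there is $\delta_0=1/E$ such that $f_v$ is $n^{O(1)}$-bounded for all complex $v$ within $\delta_0$ of a regular point.

Let $0<\epsilon\le1$. A *witness* at a regular point $u$ is a class $\gamma\in\Lambda\setminus W$ with $\gamma^2\ge-2^n$ and $\|\gamma^{0,2}\|\le\epsilon$. By (1), $\|\gamma\|\le E$. For a monomial $g$ of degree $d-4$, put
$$\pi_{\gamma,g}(v)=\gamma\cdot\omega_{f_v}(g).$$
By Lemma 5.2, $|\pi_{\gamma,g}(u)|\le E\epsilon$.

**A witness has a period that moves.** We claim that there is $\eta=1/E$ such that, if $\epsilon\le\eta$, every witness satisfies
$$|\partial_j\pi_{\gamma,g}(u)|\ge\eta\quad\text{for some }j\text{ and }g. \tag{7}$$
Here $\partial_j=\partial/\partial u_j$. Let $\mu$ be the largest of these derivatives in absolute value, and put $\xi=\gamma^{1,1}$. Since $\gamma^{2,0}\cdot F^1=0$, fact (R2) gives
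$$\phi_\xi(g\,\partial_jf_u)=-\partial_j\pi_{\gamma,g}(u)-\gamma^{0,2}\cdot\omega(g\,\partial_jf_u).$$
So $|\phi_\xi|\le E(\mu+\epsilon)$ on every column of our matrix.

By Lemma 6.1, the columns that meet the minor $\Delta_1$ form a basis of $(I_u)_{2d-4}$. By Cramer's rule, there is a functional $\psi$, with coefficients at most $E(\mu+\epsilon)$, that agrees with $\phi_\xi$ on this basis. Lemma 6.1 gives $\phi_\xi-\psi=\phi_w$ for some $w\in W\otimes\mathbb C$. Corollary 5.3, applied to $\xi-w$, now yields
$$\|\gamma-w\|\le E(\mu+\epsilon).$$

On the other hand, let $\gamma'\neq0$ be the projection of $\gamma$ to $W^\perp$. Since $W$ is real and of type $(1,1)$, this projection is orthogonal both for the intersection form and for the Hodge metric. Choose a basis of $W$ as in Definition 3.2(1). Its Gram determinant has absolute value at most $2^{\ell\rho}\le E$, and multiplies $\gamma'$ into $\Lambda$. By Proposition 5.5,
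$$\|\gamma-w\|\ge\|\gamma'\|\ge1/E.$$
Thus $\mu+\epsilon\ge1/E$, which proves the claim.

**Counting.** Fix $j$ and all coordinates other than $u_j$. We count the grid points on this line that are regular and have a witness satisfying (7) for this $j$. Divide $[-1,1]$ into intervals of length at most $\delta_1\le\delta_0/4$, with $\delta_1$ to be chosen.

Consider an interval containing a regular point $u^0$. Identify the lattices $\Lambda$ over the disc of radius $\delta_0$ about $u^0$ in the complex line. By Lemma 5.1, a witness at any point of the interval has norm at most $E$ throughout the disc of radius $\delta_0/2$. By Proposition 5.5, at most $E$ pairs $(\gamma,g)$ occur.

For each pair, $|\pi_{\gamma,g}|\le E$ on the smaller disc. Hence $|\partial_j^2\pi_{\gamma,g}|\le E$ on the interval. We can therefore fix $\delta_1=1/E$ so that $\partial_j\pi_{\gamma,g}$ varies by at most $\eta/2$ on the interval.

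If (7) holds for this pair at one point, then
$$|\pi_{\gamma,g}(t)-\pi_{\gamma,g}(t')|\ge\tfrac\eta2|t-t'|$$
for all $t,t'$ in the interval. The points where $|\pi_{\gamma,g}|\le E\epsilon$ then lie in a subinterval of length $E\epsilon$. It contains at most $1+E\epsilon2^b$ grid points.

Sum over the pairs, the intervals and $j$. The probability that $u$ is regular and has a witness is at most $E(2^{-b}+\epsilon)$, where $E$ depends on neither $b$ nor $\epsilon$. Take $\epsilon=2^{-n^{C_0}}$. For $C_0$ large, $\epsilon\le\eta$ and this probability is at most $2^{-n-1}$. ∎

### 6.2 Proof of Theorem 3.4

Now let $s$ be a polynomial in $n$ and the size of $f$, large enough that $f$ is $s$-bounded. Put $L=2^{n+2n^{C_0}}$, and define on $\Lambda$ the positive definite form
$$Q(\gamma)=\|\gamma\|^2+L\|\gamma^{0,2}\|^2=-\gamma^2+(L+4)\|\gamma^{0,2}\|^2 .$$
It depends only on the surface. By (3), every $\gamma\in\Lambda$ with $Q(\gamma)\le2^n$ lies in $W$. Also, $W$ contains $\rho$ independent lattice vectors with $Q\le2^\ell$.

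The form $Q$ can be computed to any precision in polynomial time. Indeed, the periods and the intersection matrix give the coordinates of the classes $\omega(g)$, for the monomials $g$ of degree $d-4$, and hence their Hermitian Gram matrix. By Lemma 5.2, its eigenvalues lie between $1/E$ and $E$. The number $\|\gamma^{0,2}\|^2$ is the value of the dual Hermitian form on the holomorphic periods of $\gamma$.

By Proposition 5.5, the least eigenvalue of $Q$ in our basis is at least $1/E$. So we can compute a rational form $Q'$ of polynomial size with $Q/2\le Q'\le2Q$.

Lattice reduction [LLL, (1.12) and (1.26)] produces in polynomial time a basis $v_1,\dots,v_r$ of $\Lambda$ with the following property. For any $\rho$ independent lattice vectors, $Q'(v_1),\dots,Q'(v_\rho)$ are at most $2^{r-1}$ times the largest value of $Q'$ on those vectors. Hence
$$Q'(v_j)\le2^{r+\ell}\le2^{n-1}\qquad(j\le\rho).$$

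The algorithm returns the $v_j$ with $Q'(v_j)\le2^{n-1}$. They all lie in $W$, so they are exactly $v_1,\dots,v_\rho$. Being part of a basis of $\Lambda$, they generate $W\cap\Lambda$. ∎

## 7. Equations for the adjugate matrix

### 7.1 Proof of Proposition 3.5

For a linear form $l$, consider
$$\det(A(x)+t\,lB)=f+t\,lq_1+t^2l^2q_2+t^3l^3q_3+\cdots.$$
These forms are determinants of linear matrices, so $\gamma$ stays of type $(1,1)$ for small $t$. Its period against any $g\in S_{d-4}$ is therefore identically zero. Expand this period by (R2). The coefficients of $t$, $t^2$ and $t^3$ give (4), (5) and (6) for $G=gl$, $gl^2$ and $gl^3$ respectively. Such products span the three spaces of test forms.

By Lemma 6.1 and Section 4.1, the restriction of $P$ to $S_{2d-4}$ has kernel $I_{2d-4}$. Since $S/I$ is Gorenstein, the pairing $(G,q)\mapsto P(Gq)$ between $(S/I)_{2d-4-e}$ and $(S/I)_e$ is perfect. Taking $e=d-1$ identifies the solutions of (4). Taking $e=d-2$ and $e=d-3$, where $I_e=0$, shows that (5) and (6) determine $q_2$ and $q_3$. ∎

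### 7.2 Proof of Theorem 3.6

Let $s$ be a suitable polynomial in $d$, $b$ and the size of $\gamma$.

**Exact solutions.** The space $I_{2d-4}$ is spanned by integer vectors of polynomial size. So on $S_{2d-4}$ we have $P=c\,P_0$, where $P_0$ is a primitive integer functional of polynomial size. By Section 5, $1/E\le|c|\le E$. Proposition A.1 approximates the ratios of the values of $P$ on monomials, and continued fractions recover them exactly. This gives $P_0$ up to sign, and $c$ to any precision. Solving (4), we obtain a basis of the space $V$ of rational forms in $I_{d-1}$.

Let $q\in V$ have polynomial size. The map $q_1$ is injective and has an integer matrix of polynomial size. So $q=q_1(B)$ for a rational $B$ of polynomial size, and $q_2(B)$ and $q_3(B)$ have polynomial size too. The left sides of (5) and (6) are $c$ times known injective integer linear maps. The right sides can be approximated by Proposition A.1. We solve these systems approximately, and recover $q_2(B)$ and $q_3(B)$ exactly by continued fractions.

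**The Jordan product.** Identify $V$ with $\mathrm{Mat}_d(\mathbb Q)$ by $q_1(B)\mapsto A_0^{-1}B$. The algorithm does not know this identification. It does know the elements $\partial_if$, which correspond to $M_i=A_0^{-1}A_i$.

At $x=(1,0,0,0)$, the ratio $q_j(B)/f$ is the $j$-th elementary symmetric function of the eigenvalues of $A_0^{-1}B$. By Newton's identities, we can evaluate $\operatorname{tr}M^2$ and $\operatorname{tr}M^3$ for $M\in V$. Polarization gives
$$\operatorname{tr}(MM')\quad\text{and}\quad\operatorname{tr}\big((MM'+M'M)M''\big).$$
The first form is nondegenerate. Hence we can compute the product $M\circ M'=MM'+M'M$ on $V$.

**The matrices.** The characteristic polynomial of $M_1$ is $f(y,-1,0,0)/f(1,0,0,0)$. Factor it, and let $K$ be the field generated by one root. The corresponding spectral projector $e$ has rank one. It is a polynomial in $M_1$, so it can be computed in $V\otimes K$ using $\circ$.

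The operator $M\mapsto e\circ M$ has eigenvalues $2$, $1$ and $0$. In a basis of $K^d$ where $e$ is the first diagonal matrix unit, its eigenspaces are
$$V_2=Ke,\qquad V_1=N\oplus N',\qquad V_0=\mathrm{Mat}_{d-1}(K).$$
Here $N$ is the rest of the first column and $N'$ is the rest of the first row.

Through $\circ$, the space $V_0$ acts on $N$ by left multiplication and on $N'$ by right multiplication. Both actions are absolutely irreducible. They are not isomorphic, since an isomorphism would force the elements of $V_0$ to commute, while $d-1\ge2$. So the commutant of $V_0$ on $V_1$ is $K\times K$. Compute a nonscalar element of it by linear algebra. Its two eigenspaces are $N$ and $N'$.

We do not know which eigenspace is which. Transposition preserves $\circ$ and interchanges them, so after possibly transposing all matrices we may suppose that we have chosen $N$.

Let $\varpi$ be the projection onto $Ke\oplus N$ along $N'\oplus V_0$, and let $\tau(M)e$ be the component of $M$ in $V_2$. Then $\varpi(M)=Me$ and $eMe=\tau(M)e$. For $v\in Ke\oplus N$ we have $v=ve$, and so
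$$\varpi(M\circ v)=Mve+vMe=Mv+\tau(M)v .$$
Thus we can compute left multiplication by $M$ on the $d$-dimensional space $Ke\oplus N$.

This gives matrices $M_i'$ that are simultaneously conjugate to the $M_i$, or to their transposes. Multiply the first row of $\sum x_iM_i'$ by $f(1,0,0,0)=\det A_0$. The result has determinant $f$ and is equivalent to $A(x)$ or to its transpose. All the steps take polynomial time. ∎

## Appendix A. Computing periods

We use Sertöz's method of continuation from the Fermat surface [Ser]. The estimates of Section 5 bound its cost.

**Proposition A.1.** *Let $f$ be a smooth rational form, and let $\gamma_1,\dots,\gamma_r$ be the basis of Proposition 5.5. Its intersection matrix can be computed in time polynomial in the size of $f$. The periods $\gamma_i\cdot\omega(g)$, for the monomials $g$ of degree $kd-4$ with $k\le4$, can be computed to within $2^{-N}$ in time polynomial in $N$ and the size of $f$.*

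*Proof.* Take $s$ polynomial in the size of $f$, at least that size, and such that $f$ is $s$-bounded. The intersection matrix is the same as at $\Phi$.

At each point $t_j$ of Lemma 5.4, choose monomials that form bases of $(S/J)_{kd-4}$ for $k=1,2,3$. Their residues form a basis $\mathcal B_j$ of $H$.

Fact (R1) lowers the pole order $k$ by solving a linear system over $\mathbb Q(i)$ of size polynomial in $k$ and $s$. Reduction to $\mathcal B_j$ is a composition of at most $k$ such linear maps. So the coordinates of $\omega(g)$ in $\mathcal B_j$ can be computed exactly, in time polynomial in $k$, $s$ and the size of $g$.

Let $g$ be one of the monomials defining $\mathcal B_{j+1}$. Transport $\omega_{f_t}(g)$ to $t_j$ and expand it in $\mathcal B_j$. The coordinates are holomorphic functions of $t$. By (R2) and the previous paragraph, we can compute their first $N'$ Taylor coefficients at $t_j$ exactly, in time polynomial in $N'$ and $s$.

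These functions are bounded by $E$ on the disc $|t-t_j|\le2|t_{j+1}-t_j|$. Indeed, the class has Hodge norm at most $E$ at $t$, by Lemma 5.2(1), and hence at $t_j$, by Lemma 5.1. By Lemma 5.2(2), it is a combination, with coefficients at most $E$, of residues of monomials with $k\le3$. These residues have coordinates at most $E$ in $\mathcal B_j$.

Consequently, the matrix expressing $\mathcal B_{j+1}$ in $\mathcal B_j$ has entries at most $E$, and $N'$ terms of the series give it to within $E2^{-N'}$. The product of the $T\le s^{O(1)}$ matrices is then known to within $E2^{-N'}$.

The initial periods are given by (R4), and the values of $\Gamma$ at rational points can be approximated in polynomial time. Take $N'=N+s^{O(1)}$, and reduce the required monomials to $\mathcal B_T$. ∎

## References

[ACG] A. Aravind, A. Chatterjee, S. Ghosh, R. Gurjar, R. Raj, C. Saha, *Learning read-once determinants and the principal minor assignment problem*, arXiv:2603.04255.

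[Bea] A. Beauville, *Determinantal hypersurfaces*, Michigan Math. J. 48 (2000).

[BG] E. Bombieri, W. Gubler, *Heights in Diophantine geometry*, Cambridge University Press, 2006.

[CG] J. Carlson, P. Griffiths, *Infinitesimal variations of Hodge structure and the global Torelli problem*, Journées de géométrie algébrique d'Angers, 1980.

[CGGH] J. Carlson, M. Green, P. Griffiths, J. Harris, *Infinitesimal variations of Hodge structure I*, Compositio Math. 50 (1983).

[CLO] D. Cox, J. Little, D. O'Shea, *Using algebraic geometry*, Springer, 2005.

[CPS] M. G. Cifani, G. P. Pirola, E. Schlesinger, *Reconstructing curves from their Hodge classes*, arXiv:2104.05576.

[Dix] A. C. Dixon, *Note on the reduction of a ternary quantic to a symmetrical determinant*, Proc. Cambridge Philos. Soc. 11 (1902).

[DJPT] C. Doran, J. Jones, E. Pichon-Pharabod, A. Thompson, *Computational tools for families of elliptic surfaces: Néron–Severi and mirror symmetry*, arXiv:2611.41585.

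[GGK] T. George, A. Goncharov, R. Kenyon, *The inverse spectral map for dimers*, Math. Phys. Anal. Geom. 26 (2023).

[GGKS] A. Garg, N. Gupta, N. Kayal, C. Saha, *Determinant equivalence test over finite fields and over $\mathbb Q$*, ICALP 2019.

[GN] T. Gulliksen, O. Negård, *Un complexe résolvant pour certains idéaux déterminantiels*, C. R. Acad. Sci. Paris 274 (1972).

[Gri] P. Griffiths, *On the periods of certain rational integrals I, II*, Ann. of Math. 90 (1969).

[GS] P. Griffiths, W. Schmid, *Locally homogeneous complex manifolds*, Acta Math. 123 (1969).

[Kay] N. Kayal, *Affine projections of polynomials*, STOC 2012, 643–662.

[KNS] N. Kayal, V. Nair, C. Saha, *Average-case linear matrix factorization and reconstruction of low width algebraic branching programs*, Comput. Complexity 28 (2019).

[Len] A. K. Lenstra, *Factoring polynomials over algebraic number fields*, EUROCAL 1983.

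[LLL] A. K. Lenstra, H. W. Lenstra, L. Lovász, *Factoring polynomials with rational coefficients*, Math. Ann. 261 (1982).

[LO] J. Lagarias, A. Odlyzko, *Solving low-density subset sum problems*, J. ACM 32 (1985).

[LS1] P. Lairez, E. C. Sertöz, *A numerical transcendental method in algebraic geometry*, arXiv:1811.10634.

[LS2] P. Lairez, E. C. Sertöz, *Separation of periods of quartic surfaces*, arXiv:2011.12316.

[MS] H. Movasati, E. C. Sertöz, *On reconstructing subvarieties from their periods*, arXiv:1908.03221.

[Pha] F. Pham, *Formules de Picard–Lefschetz généralisées et ramification des intégrales*, Bull. Soc. Math. France 93 (1965).

[Ser] E. C. Sertöz, *Computing periods of hypersurfaces*, Math. Comp. 88 (2019).

[Sim] C. Simpson, *Harmonic bundles on noncompact curves*, J. Amer. Math. Soc. 3 (1990).

[SS] G. Scheja, U. Storch, *Über Spurfunktionen bei vollständigen Durchschnitten*, J. Reine Angew. Math. 278/279 (1975).
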